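\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\cpx}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\beps}{\bar{\epsilon}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{alg}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Quasi-Optimal Low Rank Tensor Approximations]
{Quasi-Optimal Low Rank Tensor Approximations at Every Noise Level}
\author{Claude}
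\date{Autonomous unpublished manuscript}

\begin{abstract}
Nie's generating polynomial method gives a rank-$r$ approximation with error $O(\eps)$ when a tensor lies at a sufficiently small distance $\eps$ from a nondegenerate rank-$r$ tensor. The threshold and the constant depend on the tensor. We remove the smallness assumption and give a constant that is independent of the dimensions, the rank and the sizes of the rank-$1$ terms. Let $\chi$ be the product of the condition numbers of two factor matrices, and let $\theta$ be the angular separation in the third. For every fixed $\delta>0$, a randomized polynomial time algorithm returns a rank-$r$ tensor with error $O(\chi^{1+\delta}\eps/\theta)$, up to an arbitrarily small additive term. Lowering the exponent of $\chi$ below $1$ is NP-hard. If no separation is assumed, the factor is $\chi^{O(1)}\sqrt{\log 2r}$. Symmetric tensors are also treated.
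\end{abstract}

\maketitle

\section{Introduction}

Let $\cpx^{n_1\times\cdots\times n_m}$ be the space of complex tensors of order $m\ge3$, with the Frobenius norm $\|\cdot\|$. A nonzero outer product $u^1\otimes\cdots\otimes u^m$ is a rank-$1$ tensor. The rank of a tensor is the least number of rank-$1$ tensors that sum to it. The symmetric rank of a symmetric tensor is defined in the same way, with terms $\lambda u^{\otimes m}$.

\subsection{Low rank approximations}

A given tensor $\mF$ may have no best rank-$r$ approximation \cite{dSL}, and finding one is NP-hard already for $r=1$ \cite{HL}. It is therefore natural to compete only with nondegenerate rank-$r$ tensors $\mX$, and to look for $\hat\mX$ of rank at most $r$ such that
\begin{equation}\label{quasi}
\|\mF-\hat\mX\|\le K\,\|\mF-\mX\|.
\end{equation}
Nie \cite[Theorems 4.3, 5.3]{Nie14} proved \eqref{quasi} for the generating polynomial method, under linear independence conditions on $\mX$, when $\|\mF-\mX\|$ is small enough. Both the threshold and $K$ depend on $\mF$ and on a generic choice made by the algorithm. The later results in \cite{Nie17,NWZ} have the same local form.

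Quantitative analyses of Jennrich's algorithm \cite{BCMV,GVX} allow noise that is inverse polynomial in the dimension and the condition numbers, and they lose polynomial factors. For joint diagonalization, He and Kressner \cite{HK1,HK2} proved $O(\eps)$ bounds that need no eigenvalue gaps, with factors polynomial in the dimension. Sum of squares and spectral methods \cite{MSS,HSS} tolerate much larger noise, for components that are nearly orthogonal or can be made so. Their guarantees concern the recovery of components, not the ratio in \eqref{quasi}. General approximation algorithms \cite{BCV,SWZ} either take time exponential in $r$ or return a tensor of rank about $r^2$. Recent work on exact decompositions \cite{KMW,Siv} enlarges the range of $r$, which we do not attempt. We know of no earlier polynomial time algorithm that keeps the rank $r$ and achieves \eqref{quasi} at every noise level with $K$ independent of the dimensions and the rank.

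\subsection{Contributions}

Fix $2\le p<m$. We write the competing tensor as
\begin{equation}\label{X}
\mX=\sum_{s} a_s\otimes b_s\otimes c_s,
\end{equation}
where $a_s\in\cpx^{n_1}$, and $b_s$ and $c_s$ are rank-$1$ tensors in the modes $2,\dots,p$ and $p+1,\dots,m$. Let $A$ and $B$ be the matrices with columns $a_s$ and $b_s$. We call $\mX$ \emph{admissible} if it has between $1$ and $r$ terms, and $A,B$ have full column rank and condition numbers at most $\kappa_1,\kappa_2$. Put
\[
\chi=\kappa_1\kappa_2,\qquad \theta=\min_{s\ne t}\sin\angle(c_s,c_t)
\]
($\theta=1$ if there is one term). The norms of the $c_s$ are unrestricted, so the terms may differ in size by any amount. For every $\mF$ and every fixed $\delta>0$, we obtain the following, up to an additive error that can be made exponentially small.
\begin{itemize}
\item The bound \eqref{quasi} holds with $K=O(\sqrt m\,\chi^{1+\delta}/\theta)$, in time polynomial in $\chi$ and the size of $\mF$ (Theorem~\ref{thm:main}). For bounded $m$, $\chi$ and $1/\theta$, this is a constant factor approximation.
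\item The exponent $1$ of $\chi$ is optimal. It is NP-hard to achieve $\chi^{1-\delta}$, even with extra factors polynomial in the dimensions and in $1/\theta$ (Theorem~\ref{thm:hard}).
\item If $p=2$, the separation can be dropped, and the $c_s$ may even be parallel. Then $K=O(\sqrt m\,\chi^{1+\delta}(\kappa_1+\kappa_2)\sqrt{\log 2r})$ (Theorem~\ref{thm:nogap}).
\item For symmetric tensors with linearly independent components, the output can be taken of symmetric rank at most $r$, again with $K$ independent of the dimension and the rank. If only tensor powers of the components are independent, we lose a factor $\sqrt r$ (Theorem~\ref{thm:sym}).
\end{itemize}
The hypotheses of \cite[Theorem 5.3]{Nie14} imply $\chi<\infty$ and $\theta>0$ when $m=3$. For $m>3$ they do so, after permuting modes, whenever the vectors in some mode other than the first are pairwise nonparallel. Theorem~\ref{thm:sym} covers all the decompositions allowed in \cite[Theorem 4.3]{Nie14}.

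We do not know whether the factors $\sqrt{\log 2r}$ and $\sqrt r$ can be removed. The algorithms solve large semidefinite programs, and we make no claim about their practical speed.

In \S\ref{sc:pre} we collect some tools. In \S\ref{sc:frame} we introduce generating frames and show how to compute them. They are turned into low rank approximations in \S\ref{sc:sym} for symmetric tensors, in \S\ref{sc:nonsym} for nonsymmetric tensors, and in \S\ref{sc:nogap} without separation. The lower bound is proved in \S\ref{sc:hard}.

\section{Preliminaries}\label{sc:pre}

\noindent{\bf Notation}\,
The letter $C$ denotes absolute constants, which may change from line to line. The norm $\|\cdot\|$ is Euclidean or Frobenius, $\|\cdot\|_2$ is the operator norm, and $\dagger$ denotes the pseudoinverse. For $w\neq0$ let
\[
\dist(c,w)=\min_{t\in\cpx}\|c-tw\|,\qquad \sin(c,w)=\dist(c,w)/\|c\|\quad(c\neq 0).
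\]
For unit vectors, $\|uu^*-vv^*\|=\sqrt2\sin(u,v)$, so $\sin$ is a Euclidean metric on lines. If also $v^*u\ge0$, then $\|u-v\|\le\sqrt2\sin(u,v)$. For $S\in\cpx^N\otimes\cpx^d$ and $0\ne w\in\cpx^d$, let $\res(S,w)$ be the distance from $S$ to the subspace $\cpx^N\otimes w$. For a matrix $B$ with columns $b_s$, we often use
\begin{equation}\label{riesz}
\sigma_{\min}(B)^2\sum_s\|g_s\|^2\le\Big\|\sum_s b_s\otimes g_s\Big\|^2\le\|B\|_2^2\sum_s\|g_s\|^2 .
\end{equation}

\subsection{The computational setting}

The algorithms receive $\mF,r,\kappa_1,\kappa_2$ and parameters $\delta\in[0,1]$, $\gamma\in(0,\frac12]$. They are not told $\mX$ or $\theta$. In the analysis we fix an admissible $\mX$ and put
\[
\eps=\|\mF-\mX\|,\qquad \beps=\eps+\gamma\|\mF\|,\qquad \Delta=2\chi^\delta .
\]
By moving scalars into the $c_s$, we assume $\sigma_{\min}(A)=\sigma_{\min}(B)=1$.

As is customary, we count exact arithmetic operations, comparisons, Hermitian eigendecompositions, and Gaussian or uniform samples. We do not analyze rounding errors. An algorithm is called \emph{efficient} if its count is bounded by a fixed polynomial in $m$, the number of entries of $\mF$, $\chi$, $\log(1/\gamma)$ and
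\[
r^{\nu},\qquad \nu=\min\{1/\delta,\ \log_2(2\chi)\}.
\]
This is polynomial time for fixed $\delta>0$. It is also polynomial time for $\delta=0$ if $\chi$ is bounded. Success probabilities can be raised by repeating an algorithm and keeping the best output.

\subsection{Four standard tools}

The first is the truncated higher order SVD \cite{DMV}.

\begin{lem}\label{lem:hosvd}
For $S\in\cpx^N\otimes\cpx^{d_1}\otimes\cdots\otimes\cpx^{d_q}$, let $w(S)=w_1\otimes\cdots\otimes w_q$, where $w_i$ is a dominant unit left singular vector of the flattening of $S$ along $\cpx^{d_i}$. Then $\res(S,w(S))\le\sqrt q\,\res(S,c)$ for every rank-$1$ tensor $c$ in the last $q$ modes.
\end{lem}
\begin{proof}
Let $P_i$ be the orthogonal projection onto $w_i$ in its mode. These projections commute, so $I-\prod_iP_i\preceq\sum_i(I-P_i)$. The Eckart--Young theorem gives $\|S-P_iS\|\le\res(S,c)$.
\end{proof}

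The second is the constant factor approximation of weighted $k$-means.

\begin{lem}[\cite{MP}, see also \cite{JV}]\label{lem:means}
Given points $x_1,\dots,x_N$ of a Euclidean space, weights $\omega_l\geq0$ and an integer $r\ge1$, one can find in polynomial time a set $J$ of at most $r$ indices for which $\sum_l\omega_l\min_{j\in J}\|x_l-x_j\|^2$ is at most $C$ times its minimum over such sets.
\end{lem}

The third is a one-sided Johnson--Lindenstrauss lemma \cite{JL}.

\begin{lem}\label{lem:jl}
Let $d=1+\lceil\log(10r)/\log\Delta\rceil$. Let $G$ have $d$ rows and independent centered complex Gaussian entries of variance $1/d$. With probability at least $0.99$,
\[
\dist(c_s,c_t)\le4\Delta\dist(Gc_s,Gc_t)\quad\text{for all } s,t.
\]
\end{lem}
\begin{proof}
The image of the component of $c_s$ orthogonal to $c_t$ is independent of $Gc_t$. Hence $\dist(Gc_s,Gc_t)^2=\dist(c_s,c_t)^2Z/d$, where $Z$ has the Gamma distribution with shape $d-1$. Since $\Pr(Z\le z)\le z^{d-1}/(d-1)!\le(ez/(d-1))^{d-1}$, a given pair fails with probability at most $\Delta^{-2(d-1)}\le(10r)^{-2}$.
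\end{proof}

The fourth is a net that is accurate at all scales around a given point.

\begin{lem}\label{lem:net}
For a unit vector $w\in\cpx^d$ and $\rho\in(0,1)$, one can list a set $\mathcal N(w)$ of at most $(C/\rho)^{2d}\log(2/\gamma)$ unit vectors such that every $c\in\cpx^d$ satisfies
\[
\min_{w'\in\mathcal N(w)}\dist(c,w')\le\rho\,\big(\dist(c,w)+\gamma\|c\|\big).
\]
\end{lem}
\begin{proof}
The points of norm at most $2$ in the cubic grid of mesh $\rho/(4\sqrt{2d})$ form a $\rho/4$-net of the unit ball. By a volume comparison there are at most $(C/\rho)^{2d}$ of them. Normalize the nonzero vectors $w+tg$, where $g$ is in this net and $t=2,1,\frac12,\dots$, stopping at the first $t\le\gamma$. We may assume $\|c\|=1$ and $w^*c\ge0$. The smallest listed $t\ge\|c-w\|$ is at most $\max\{2\sqrt2\dist(c,w),\gamma\}$, and some $w+tg$ is within $t\rho/4<1$ of $c$.
\end{proof}

\section{Generating frames for tensors}\label{sc:frame}

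In this section we group the modes as in \eqref{X} and regard $\mF$ as a cubic tensor. The product structure of $b_s$ and $c_s$ is not used. For $y\in\cpx^{n_1}$ let $\mF(y)=\sum_iy_i\mF_{i,:,:}$, so that $\mX(y)=\sum_s(a_s^Ty)\,b_s\otimes c_s$.

\subsection{Definition and properties}

If $\res(\mF(y),w)=0$, then $(y^T\mathbf x_1)(\xi^T\mathbf x_3)$ is a generating polynomial for $\mF$ in the sense of \cite{Nie14}, for every $\xi$ with $\xi^Tw=0$. We look for many approximate relations of this reducible form, with the vectors $y$ spread evenly over all directions.

\begin{defi}
A \emph{generating frame} is a list of vectors $y_1,\dots,y_N\in\cpx^{n_1}$, with nonzero \emph{labels} $w_1,\dots,w_N$ in the third mode, such that
\[
I\preceq\sum_ly_ly_l^*\preceq4\kappa_1^2I .
\]
Its \emph{residual} is $R=\big(\sum_l\res(\mF(y_l),w_l)^2\big)^{1/2}$.
\end{defi}

For any tensor $\mathcal E$, the map $y\mapsto\|\mathcal E(y)\|^2$ is a positive semidefinite form of trace $\|\mathcal E\|^2$. So every frame satisfies
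\begin{equation}\label{bessel}
\|\mathcal E\|^2\le\sum_l\|\mathcal E(y_l)\|^2\le4\kappa_1^2\|\mathcal E\|^2 .
\end{equation}
For a frame, and for a finite set $L$ of labels, define
\[
h^2=\sum_{l,s}|a_s^Ty_l|^2\dist(c_s,w_l)^2,\qquad
D(L)^2=\sum_s\min_{w\in L}\dist(c_s,w)^2 .
\]

\begin{lem}\label{lem:basic}
\emph{(i)} Every frame satisfies
\[
D(\{w_1,\dots,w_N\})\le h\le R+2\kappa_1\eps,\qquad R\le\kappa_2h+2\kappa_1\eps .
\]
\emph{(ii)} For every nonempty $L$, some frame with labels in $L$ has $R\le\chi D(L)+2\kappa_1\eps$.
\end{lem}
\begin{proof}
(i) The first inequality follows from $\sum_l|a_s^Ty_l|^2\ge\|a_s\|^2\ge1$. Project the third mode of $\mX(y_l)$ orthogonally to $w_l$ and apply \eqref{riesz}. This shows that the residual of the frame for $\mX$ lies between $h$ and $\kappa_2h$. By \eqref{bessel} it differs from $R$ by at most $2\kappa_1\eps$.

(ii) Take the columns $y_s$ of $\kappa_1(A^T)^\dagger$, together with an orthonormal basis of $\ker A^T$. The resulting matrix has singular values in $[1,\kappa_1]$. Label $y_s$ by the element of $L$ closest to $c_s$, and label the other vectors arbitrarily. Then $h=\kappa_1D(L)$, and (i) applies.
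\end{proof}

\subsection{An algorithm for generating frames}

By Lemma~\ref{lem:basic}, good frames have good labels, and good labels support good frames. A round trip loses a factor $\chi$. We win this back by refining the labels on a net, which has polynomial size after a random projection.

For a fixed label $w$, write $\res(\mF(y),w)^2=y^*Q_wy$ with $Q_w\succeq0$. The least squared residual of a frame with labels in $L$ is the value of the semidefinite program
\begin{equation}\label{sdp}
\min\ \sum_{w\in L}\tr(Q_wM_w)\quad\text{s.t.}\quad M_w\succeq0,\quad I\preceq\sum_{w\in L}M_w\preceq4\kappa_1^2I .
\end{equation}
Indeed, spectral decompositions of the $M_w$ turn a feasible point into a frame. Carath\'eodory's theorem, applied to the pairs $(yy^*,y^*Q_wy)$, reduces it to at most $n_1^2+1$ rescaled vectors with the same residual.

\begin{alg}\label{alg:frame}
Generating frames.
\begin{itemize}
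\item[Step 1] Draw $G$ as in Lemma~\ref{lem:jl}, and apply it to the third mode of $\mF$ to get $\mF'$.
\item[Step 2] Start with the standard basis of $\cpx^{n_1}$ and arbitrary unit labels in $\cpx^d$.
\item[Step 3] Repeat the following $\lceil\log_2(1/\gamma)\rceil$ times. Let $L=\bigcup_l\mathcal N(w_l)$, with $\rho=1/(2\chi)$. Find a feasible point of \eqref{sdp} for $\mF'$ whose value is within $\gamma^2\|\mF'\|^2$ of the optimum. Extract from it a new frame with at most $n_1^2+1$ vectors.
\item[Step 4] Output the matrix $Y=[y_1\ \cdots\ y_N]$.
\end{itemize}
\end{alg}

\begin{theorem}\label{thm:frame}
Algorithm~\ref{alg:frame} is efficient. With probability at least $0.97$, there are indices $s(1),\dots,s(N)$ such that
\begin{equation}\label{hidden}
\Big(\sum_{l,s}|a_s^Ty_l|^2\dist(c_s,c_{s(l)})^2\Big)^{1/2}\le800\,\Delta\kappa_1\beps .
\end{equation}
\end{theorem}
\begin{proof}
We have $(C\chi)^{2d}\le(C\chi)^4(10r)^{2\log(C\chi)/\log\Delta}$ and $\log(2\chi)/\log\Delta\le\nu$. So $|L|$ is within the allowed bound. The program \eqref{sdp} has a bounded feasible set and the strictly feasible point $M_w=2I/|L|$. An interior point method \cite{NN} reaches the required accuracy with a number of operations polynomial in its size and in $\log(\kappa_1/\gamma)$.

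Let $\mX'=\sum_sa_s\otimes b_s\otimes Gc_s$ and $\eps'=\|\mF'-\mX'\|$. The map $G$ preserves squared norms in expectation. By Markov's inequality, with probability at least $0.97$ we have $\eps'\le10\eps$, $\|\mF'\|\le10\|\mF\|$ and the conclusion of Lemma~\ref{lem:jl}.

We apply Lemma~\ref{lem:basic} to $\mF'$ and $\mX'$. By \eqref{riesz}, $(\sum_s\|Gc_s\|^2)^{1/2}\le\|\mX'\|\le\|\mF'\|+\eps'$. If the current residual is $R$, then Lemma~\ref{lem:net} and part (i) give
\[
\chi D(L)\le\tfrac12\big(R+2\kappa_1\eps'+\gamma(\|\mF'\|+\eps')\big).
\]
By part (ii), the next residual is at most
\[
\chi D(L)+2\kappa_1\eps'+\gamma\|\mF'\|\le\tfrac12R+4\kappa_1\eps'+2\gamma\|\mF'\| .
\]
The first residual is at most $\|\mF'\|$, so the last is at most $8\kappa_1\eps'+5\gamma\|\mF'\|$. By part (i), the last frame has $h\le100\kappa_1\beps$ with respect to $\mX'$.

Let $s(l)$ minimize $\sin(Gc_s,w_l)$ over $s$. The triangle inequality gives $\sin(Gc_s,Gc_{s(l)})\le2\sin(Gc_s,w_l)$. Hence $\dist(c_s,c_{s(l)})\le8\Delta\dist(Gc_s,w_l)$, and \eqref{hidden} follows.
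\end{proof}

If the $c_s$ are separated, the slices $\mF(y_l)$ are close to multiples of single terms.

\begin{cor}\label{cor:slices}
Suppose \eqref{hidden} holds and $\theta>0$. Then
\begin{align*}
\sum_l\sum_{s\ne s(l)}|a_s^Ty_l|^2\|c_s\|^2&\le(C\Delta\kappa_1\beps/\theta)^2,\\
\sum_l\big\|\mF(y_l)-(a_{s(l)}^Ty_l)\,b_{s(l)}\otimes c_{s(l)}\big\|^2&\le(C\Delta\chi\beps/\theta)^2 .
\end{align*}
\end{cor}
\begin{proof}
For $s\ne s(l)$ we have $\dist(c_s,c_{s(l)})\ge\theta\|c_s\|$, which gives the first bound. The second follows from the first, by \eqref{riesz} and \eqref{bessel}.
\end{proof}

\section{Low rank approximations for symmetric tensors}\label{sc:sym}

Let $\mF$ be a symmetric tensor of order $m$ over $\cpx^n$, and let $1\le k\le(m-1)/2$. We compete with
\begin{equation}\label{Xsym}
\mX=\sum_s\lambda_su_s^{\otimes m},\qquad\|u_s\|=1,\quad\lambda_s\ne0,
\end{equation}
where there are at most $r$ terms and the matrix $U$ with columns $u_s^{\otimes k}$ has full column rank and condition number at most $\kappa$.

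\subsection{An algorithm for rank-$r$ approximation}

We group the slices of a frame by a weighted version of the random partition in \cite{CKR}. Each group then gives an estimate of one term.

\begin{alg}\label{alg:sym}
Symmetric rank-$r$ approximation.
\begin{itemize}
\item[Step 1] View $\mF$ as an $n^k\times n^k\times n^{m-2k}$ tensor, and run Algorithm~\ref{alg:frame} with $\kappa_1=\kappa_2=\kappa$. Put $S_l=\mF(y_l)$ and give $l$ the weight $\|S_l\|^2$. Ignore indices of weight zero.
\item[Step 2] Order the indices by sampling without replacement, with probabilities proportional to the weights. Assign each $l$ to the first $j$ with $\sin(S_l,S_j)\le1/(4\kappa)$. This partitions the indices. Keep the $r$ heaviest parts, or all parts if there are fewer.
\item[Step 3] For each kept part $J$, let $\Xi_J=\sum_{l\in J}e_l\otimes S_l$ and $\mT_J=((Y^T)^\dagger\otimes I)\,\Xi_J$. Let $v_J\in\cpx^n$ be a dominant unit left singular vector of the flattening of $\mT_J$ along the first of its $m$ modes.
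\item[Step 4] Output the orthogonal projection $\hat\mX$ of $\mF$ onto the span of the $v_J^{\otimes m}$.
\end{itemize}
\end{alg}

\subsection{Performance analysis}

\begin{theorem}\label{thm:sym}
Algorithm~\ref{alg:sym} is efficient, and $\hat\mX$ has symmetric rank at most $r$. For every symmetric $\mF$ and every $\mX$ as in \eqref{Xsym}, with probability at least $0.9$,
\[
\|\mF-\hat\mX\|\le
\begin{cases}
Cm^{3/2}\kappa^{5+2\delta}\,\beps&\text{if }k=1,\\
Cm^{3/2}\kappa^{5+2\delta}\sqrt r\,\beps&\text{if }k>1.
\end{cases}
\]
\end{theorem}
\begin{proof}
Let $\varsigma=\sigma_{\min}(U)\in[1/\kappa,1]$, and note that $\|U\|_2\le\kappa$. Take $a_s=b_s=u_s^{\otimes k}/\varsigma$ and $c_s=\varsigma^2\lambda_su_s^{\otimes(m-2k)}$. For $s\neq t$ we have $\sin(u_s^{\otimes k},u_t^{\otimes k})\ge\varsigma$. The quantity $\sin(u^{\otimes j},v^{\otimes j})$ is nondecreasing in $j$ and at most $\sqrt j\sin(u,v)$. Hence $\theta\ge1/(\sqrt m\kappa)$, and the tensors $z_s=u_s^{\otimes(m-k)}$ satisfy $\sin(z_s,z_t)\ge1/\kappa$.

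Assume \eqref{hidden}, and put $\eta_{ls}=\lambda_sy_l^Tu_s^{\otimes k}$. By Corollary~\ref{cor:slices},
\begin{equation}\label{tau}
\sum_l\Big(\|S_l-\eta_{l,s(l)}z_{s(l)}\|^2+\sum_{s\ne s(l)}|\eta_{ls}|^2\Big)\le\tau^2,\qquad\tau=C\sqrt m\,\Delta\kappa^3\beps .
\end{equation}
Let $I_s=\{l:s(l)=s\}$ and $\Xi_s=(Y^T\otimes I)\lambda_su_s^{\otimes m}$. The left side of \eqref{tau} equals $\sum_s\|\Xi_{I_s}-\Xi_s\|^2$. Also $|\lambda_s|\le\|\Xi_s\|\le2\kappa|\lambda_s|$.

We first show that the kept parts are close to the sets $I_s$. Call $l$ \emph{good} if $\sin(S_l,z_{s(l)})\le1/(8\kappa)$, and \emph{bad} otherwise. By \eqref{tau}, the bad indices have total weight at most $\beta=64\kappa^2\tau^2$. Let $G_s$ be the set of good indices in $I_s$. Let $B_s$ be the set of bad $j$ with $\sin(S_j,z_s)\le3/(8\kappa)$. The sets $B_s$ are disjoint, and an element of $G_s$ can only be assigned to an element of $G_s\cup B_s$.

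If the first element of $G_s\cup B_s$ in the random order lies in $G_s$, then its part $J_s$ contains $G_s$ and no other good index. Otherwise call $s$ \emph{spoiled} and put $J_s=\emptyset$. The weight of $G_s$ times the probability that $s$ is spoiled is at most the weight of $B_s$. So with probability at least $0.99$, the spoiled sets $G_s$ have total weight at most $100\beta$. The parts other than the $J_s$ then have total weight at most $101\beta$.

There are at most $r$ parts $J_s$. Hence those discarded in Step~2 can be matched to distinct kept parts that are not of this form and are at least as heavy. Their total weight is therefore at most $101\beta$, and we redefine them to be empty. The symmetric differences of $J_s$ and $I_s$ now have total weight at most $C\beta$. Thus $f_s=\|\Xi_{J_s}-\Xi_s\|$ satisfies
\[
f:=\Big(\sum_sf_s^2\Big)^{1/2}\le C\kappa\tau .
\]

Call $s$ \emph{found} if $f_s\le|\lambda_s|/2$. By \eqref{riesz}, the terms of $\mX$ that are not found have a sum of norm at most $2\kappa f$. Let $s$ be found, so that $J_s\neq\emptyset$, and write $v_s=v_{J_s}$. Since $\|(Y^T)^\dagger\|_2\le1$, we have $\|\mT_{J_s}-\lambda_su_s^{\otimes m}\|\le f_s$. By the choice of $v_s$, this gives $\res$-type error at most $f_s$ for the projection of $\mT_{J_s}$ onto $v_s$ in the first mode, and hence $|\lambda_s|\sin(u_s,v_s)\le2f_s$. After a change of phase, $|\lambda_s|\,\|u_s-v_s\|\le3f_s$. By Step~4,
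\[
\|\mF-\hat\mX\|\le\eps+2\kappa f+\Big\|\sum_{s\text{ found}}\lambda_s(u_s^{\otimes m}-v_s^{\otimes m})\Big\| .
\]
The last term is at most $3m\sqrt r f$, which proves the bound for $k>1$.

Let $k=1$, and let $V$ have the columns $v_s$ for found $s$. The dominant singular value of the flattening of $\mT_{J_s}$ is at least $|\lambda_s|/2$, while $\|\Xi_{J_s}\|\le(2\kappa+\frac12)|\lambda_s|$. So $v_s=(Y^T)^\dagger\xi_s$, where $\xi_s$ is supported on $J_s$ and $\|\xi_s\|\le5\kappa$. These supports are disjoint, so $\|V\|_2\le5\kappa$. Write
\[
u_s^{\otimes m}-v_s^{\otimes m}=(u_s-v_s)\otimes u_s^{\otimes(m-1)}+v_s\otimes\big(u_s^{\otimes(m-1)}-v_s^{\otimes(m-1)}\big).
\]
Apply \eqref{riesz} to the last mode of the first summand and to the first mode of the second. This bounds the last term above by $3\kappa f+15m\kappa f$.
\end{proof}

\section{Low rank approximations for nonsymmetric tensors}\label{sc:nonsym}

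We return to general tensors and to $\mX$ as in \eqref{X}.

\subsection{An algorithm for rank-$r$ approximation}

By Corollary~\ref{cor:slices}, the slices of a frame concentrate near $r$ lines. It suffices to find $r$ lines that fit them about as well.

\begin{alg}\label{alg:main}
Rank-$r$ approximation.
\begin{itemize}
\item[Step 1] Run Algorithm~\ref{alg:frame} and put $S_l=\mF(y_l)$. Ignore zero slices.
\item[Step 2] Apply Lemma~\ref{lem:means} to the lines $\cpx S_l$, with the metric $\sin$ and the weights $\|S_l\|^2$, to get a set $J$.
\item[Step 3] For $j\in J$, let $\hat z_j=w(S_j)$ be the rank-$1$ tensor of order $m-1$ given by Lemma~\ref{lem:hosvd} with $N=1$.
\item[Step 4] Choose $\hat a_j\in\cpx^{n_1}$ to minimize $\|\mF-\sum_{j\in J}\hat a_j\otimes\hat z_j\|$. Output $\hat\mX=\sum_{j\in J}\hat a_j\otimes\hat z_j$.
\end{itemize}
\end{alg}

\subsection{Performance analysis}

\begin{theorem}\label{thm:main}
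Algorithm~\ref{alg:main} is efficient, and $\hat\mX$ has rank at most $r$. For every tensor $\mF$ and every admissible $\mX$ with $\theta>0$, with probability at least $0.9$,
\[
\|\mF-\hat\mX\|\le C\sqrt m\;\frac{\chi^{1+\delta}}{\theta}\,\big(\|\mF-\mX\|+\gamma\|\mF\|\big).
\]
\end{theorem}
\begin{proof}
Assume \eqref{hidden}. Put $z_s=b_s\otimes c_s$ and $\tau^2=\sum_l\dist(S_l,z_{s(l)})^2$. By Corollary~\ref{cor:slices}, $\tau\le C\Delta\chi\beps/\theta$.

In each nonempty class $\{l:s(l)=s\}$, choose the index $j$ with the least $\sin(S_j,z_s)$. Every $l$ in that class has $\sin(S_l,S_j)\le2\sin(S_l,z_s)$. So the optimum in Step~2 is at most $4\tau^2$. If $j(l)\in J$ is the center nearest to $S_l$, then
\[
\sum_l\dist(S_l,S_{j(l)})^2\le C\tau^2 .
\]
For $j=j(l)$, Lemma~\ref{lem:hosvd} gives
\[
\sin(S_j,\hat z_j)\le\sqrt m\,\sin(S_j,z_{s(l)})\le\sqrt m\,\big(\sin(S_j,S_l)+\sin(S_l,z_{s(l)})\big).
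\]
One more triangle inequality yields $\sum_l\dist(S_l,\hat z_{j(l)})^2\le Cm\tau^2$.

Let $\Pi$ be the orthogonal projection onto the span of the $\hat z_j$. Then $\hat\mX(y)=\Pi\mF(y)$ for all $y$. By \eqref{bessel},
\[
\|\mF-\hat\mX\|^2\le\sum_l\|S_l-\Pi S_l\|^2\le Cm\tau^2 .\qedhere
\]
\end{proof}

\section{Low rank approximations without separation}\label{sc:nogap}

In this section $p=2$ and $\theta$ may be zero. A slice of a frame can now mix many terms whose $c_s$ are nearly parallel, so clustering no longer works. We replace the redundant frame by an orthonormal basis whose vectors are still concentrated near single labels.

\subsection{Localized bases}

Suppose each row and each column of a matrix $M$ carries a point $x_i$ or $x'_l$ of a real Euclidean space. Let $D_\alpha$ and $D'_\alpha$ be the diagonal matrices of the $\alpha$-th coordinates of these points. The \emph{spread} of $M$ is defined by
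\[
\spr(M)^2=\sum_{i,l}|M_{il}|^2\|x_i-x'_l\|^2=\sum_\alpha\|D_\alpha M-MD'_\alpha\|^2 .
\]
It is a seminorm. For Hermitian matrices, rows and columns carry the same points. If $H$ is Hermitian, with eigenvalues $\sigma_a$ and orthonormal eigenvectors $q_a$, then for every function $f$,
\begin{equation}\label{fc}
\spr(f(H))^2=\sum_{a,b}|f(\sigma_a)-f(\sigma_b)|^2\sum_\alpha|q_a^*D_\alpha q_b|^2 .
\end{equation}
As in \cite{AY}, taking $f(t)=|t|$ and $H=\left[\begin{smallmatrix}0&M\\M^*&0\end{smallmatrix}\right]$ gives
\begin{equation}\label{abs}
\spr\big((M^*M)^{1/2}\big)\le\sqrt2\,\spr(M).
\end{equation}

We use the following facts on determinantal measures \cite{Lyons,HKPV}. For an orthogonal projection $P$ of rank $q$ on $\cpx^N$, there is a random $q$-element set $\mathbf S$ with $\Pr(T\subseteq\mathbf S)=\det P_{T,T}$ for all $T$. We call $P$ its kernel. The complement of $\mathbf S$ has kernel $I-P$. If $P_{ll}>0$, put
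\[
P\langle l\rangle=P-Pe_le_l^*P/P_{ll},
\]
which is a projection of rank $q-1$ that kills $e_l$. By Schur's determinant formula, conditioned on $l\in\mathbf S$, the set $\mathbf S\setminus\{l\}$ has kernel $P\langle l\rangle$.

The indicators of $i\in\mathbf S$ and $l\in\mathbf S$ have covariance $P_{ll}\delta_{il}-|P_{il}|^2$, and $\sum_i|P_{il}|^2=P_{ll}$. Hence the total variance of the vector $\sum_{l\in\mathbf S}x_l$ is
\begin{equation}\label{var}
\operatorname{Var}\Big(\sum_{l\in\mathbf S}x_l\Big)=\tfrac12\spr(P)^2 .
\end{equation}
By the law of total variance, conditioning does not increase the expected squared spread of the kernel.

Part (ii) below analyzes the sampling procedure of \cite{HKPV}. Selected columns of a projection are also used to build localized orbitals \cite{DLY}.

\begin{lem}\label{lem:dpp}
Let $P$ be an orthogonal projection of rank $q$. The following can be sampled in polynomial time.
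\begin{itemize}
\item[(i)] For a set $Z$ of coordinates, an orthogonal projection $P'$ with $\E\spr(P')^2\le\spr(P)^2$, such that $P'e_l\in\{0,e_l\}$ for $l\in Z$, and $P'z=Pz$ for each eigenvector $z$ of $P$ that vanishes on $Z$.
\item[(ii)] An orthonormal basis $v_1,\dots,v_q$ of the range of $P$, and indices $l_1,\dots,l_q$, such that
\[
\E\sum_{t,\alpha}\|(D_\alpha-x_{l_t,\alpha}I)v_t\|^2\le\Big(1+\frac12+\cdots+\frac1q\Big)\spr(P)^2 .
\]
\end{itemize}
\end{lem}
\begin{proof}
(i) For each $l\in Z$ in turn, reveal whether $l\in\mathbf S$. With probability $P_{ll}$ the kernel becomes $P\langle l\rangle+e_le_l^*$. Otherwise it becomes $I-(I-P)\langle l\rangle-e_le_l^*$. In both cases $e_l$ becomes an eigenvector, and the action on each eigenvector $z$ with $z_l=0$ is unchanged. The bound follows from \eqref{var}.

(ii) Choose $l$ with probability $P_{ll}/q$ and take $v=Pe_l/\sqrt{P_{ll}}$. Then continue with $P\langle l\rangle=P-vv^*$. The expected cost of this step is
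\[
\sum_l\frac{P_{ll}}q\sum_i\frac{|P_{il}|^2}{P_{ll}}\|x_i-x_l\|^2=\frac{\spr(P)^2}{q}.
\]
The index $l$ is distributed as a uniformly chosen element of $\mathbf S$. Given $l$, the other elements have kernel $P\langle l\rangle$. So $\E\spr(P\langle l\rangle)^2\le\spr(P)^2$ by \eqref{var}, and induction on $q$ finishes the proof.
\end{proof}

The terms of $\mX$ may have very different sizes, so we need a weighted version.

\begin{prop}\label{prop:loc}
Let $\Sigma\succeq0$ be a nonzero matrix of rank at most $r$. One can sample an orthonormal basis $\{v_t\}$ of its range, and indices $l_t$, such that
\[
\E\sum_{t,\alpha}\|\Sigma(D_\alpha-x_{l_t,\alpha}I)v_t\|^2\le C\log(2r)\spr(\Sigma)^2 .
\]
The time is polynomial in the size of $\Sigma$ and in the logarithm of the ratio of its extreme nonzero eigenvalues.
\end{prop}
\begin{proof}
Scale so that $\|\Sigma\|_2=1$. For $j\in\mathbb Z$ and $\sigma\ge0$, let $\xi_j(\sigma)$ be $2^{-j}$ times the length of $[0,\sigma]\cap[2^j,2^{j+1}]$. Then
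\[
\sum_j4^j|\xi_j(\sigma)-\xi_j(\sigma')|^2\le|\sigma-\sigma'|^2 .
\]
Put $\Theta_j=2\arctan\xi_j(\Sigma)$, and form the orthogonal projection
\[
P_j=\begin{bmatrix}\sin^2\Theta_j&\sin\Theta_j\cos\Theta_j\\ \sin\Theta_j\cos\Theta_j&\cos^2\Theta_j\end{bmatrix},
\]
where both blocks of coordinates carry the points $x_l$. Each block is a rational $2$-Lipschitz function of $\xi_j(\Sigma)$. So $\sum_j4^j\spr(P_j)^2\le16\spr(\Sigma)^2$ by \eqref{fc}.

Apply Lemma~\ref{lem:dpp}(i) to $P_j$, with $Z$ the second block. The result is block diagonal, and its first block is a projection $Q_j$. Thus
\[
\Omega=\sum_j4^j\spr(Q_j)^2\quad\text{satisfies}\quad\E\,\Omega\le16\spr(\Sigma)^2 .
\]
Suppose $\Sigma z=\sigma z$. Then $P_j$ fixes $(z,0)$ if $\sigma\ge2^{j+1}$, and kills it if $\sigma\le2^j$. In terms of spectral projections, this gives
\[
\mathbf 1(\Sigma\ge2^{j+1})\preceq Q_j\preceq\mathbf 1(\Sigma>2^j).
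\]
In particular $Q_{j+1}\preceq Q_j$. The projections $R_j=Q_j-Q_{j+1}$ are mutually orthogonal and sum to the projection onto the range of $\Sigma$. Only those $j$ with an eigenvalue of $\Sigma$ in $(2^j,2^{j+2})$ require any computation.

Let $\tilde\Sigma=\sum_j2^jR_j$. We have
\[
\tilde\Sigma^2=\tfrac34\sum_j4^jQ_j\succeq\tfrac34\sum_j4^j\,\mathbf 1(\Sigma\ge2^{j+1})\succeq\Sigma^2/16 .
\]
Also $Q_j=\mathbf 1(\tilde\Sigma\ge2^j)$. For two eigenvalues $2^j>\sigma'$ of $\tilde\Sigma$ we have $|2^j-\sigma'|^2\le4^j$, and $Q_j$ separates them. So \eqref{fc} gives $\spr(\tilde\Sigma)^2\le\Omega$. The triangle inequality gives $\sum_j4^j\spr(R_j)^2\le\frac52\Omega$.

Now apply Lemma~\ref{lem:dpp}(ii) to each nonzero $R_j$, and take the union of the bases. For $v$ in the range of $R_j$ and a scalar $x$,
\[
\tilde\Sigma(D_\alpha-xI)v=2^j(D_\alpha-xI)v+(\tilde\Sigma D_\alpha-D_\alpha\tilde\Sigma)v .
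\]
Conditioned on the $Q_j$, the expectation in the statement is therefore at most
\[
32\Big((1+\log r)\sum_j4^j\spr(R_j)^2+\spr(\tilde\Sigma)^2\Big)\le C\log(2r)\,\Omega .\qedhere
\]
\end{proof}

\subsection{An algorithm for rank-$r$ approximation}

\begin{alg}\label{alg:nogap}
Rank-$r$ approximation without separation.
\begin{itemize}
\item[Step 1] Run Algorithm~\ref{alg:frame} to get $Y$. Run it with the first two modes exchanged to get $Y'$. Apply $Y^T$ and $Y'^T$ to the first two modes of $\mF$. Flatten the result to a matrix $M_0$ whose columns are indexed by the second mode.
\item[Step 2] Truncate the SVD of $M_0$ to rank at most $r$, and also drop the singular values below $\gamma\|\mF\|/\sqrt r$. Call the result $M$. View it as a tensor whose fibers $g_{il}$ lie in the last $m-2$ modes.
\item[Step 3] Apply Lemma~\ref{lem:hosvd} to each slice $(g_{il})_l$ to get a unit rank-$1$ label $w_i$, and to each slice $(g_{il})_i$ to get $w'_l$. Attach $x_i=w_iw_i^*$ to the rows of $M$ with first index $i$, and $x'_l=w'_l(w'_l)^*$ to column $l$.
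\item[Step 4] Apply Proposition~\ref{prop:loc} to $\Sigma=(M^*M)^{1/2}$, with the points $x'_l$. Let $\hat a_t\otimes w'_{l_t}$ be the closest tensor of this form to $Mv_t$. Put $\hat M=\sum_t(\hat a_t\otimes w'_{l_t})v_t^*$, or $\hat M=0$ if $M=0$.
\item[Step 5] Apply $(Y^T)^\dagger$ and $(Y'^T)^\dagger$ to the first two modes of $\hat M$, and output the result $\hat\mX$.
\end{itemize}
\end{alg}

\subsection{Performance analysis}

\begin{theorem}\label{thm:nogap}
Algorithm~\ref{alg:nogap} is efficient, and $\hat\mX$ has rank at most $r$. For every tensor $\mF$ and every admissible $\mX$ with $p=2$, with probability at least $0.9$,
\[
\|\mF-\hat\mX\|\le C\sqrt{m\log(2r)}\;\chi^{1+\delta}(\kappa_1+\kappa_2)\,\big(\|\mF-\mX\|+\gamma\|\mF\|\big).
\]
\end{theorem}
\begin{proof}
The nonzero singular values of $M$ have ratio at most $4\chi\sqrt r/\gamma$, so the algorithm is efficient. There are at most $r$ vectors $v_t$, and each contributes one outer product to $\hat\mX$.

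With probability at least $0.94$, \eqref{hidden} holds for both frames. Since $\|Y\|_2\|Y'\|_2\le4\chi$ and $\mX$ has rank at most $r$, we have $\|M_0-M\|\le4\chi\beps$. By \eqref{hidden} and Lemma~\ref{lem:basic}(i), the frame $Y$ with the labels $c_{s(i)}$ has residual at most $C\Delta\chi\beps$. Applying $Y'^T$ multiplies this by at most $2\kappa_2$, and the truncation adds at most $4\chi\beps$. The same holds with the two modes exchanged. By Lemma~\ref{lem:hosvd},
\[
\sum_{i,l}\dist(g_{il},w_i)^2\le\beta^2,\qquad\sum_{i,l}\dist(g_{il},w'_l)^2\le\beta^2,
\]
where $\beta=C\sqrt m\,\Delta\chi(\kappa_1+\kappa_2)\beps$. We have $\|g_{il}\|\sin(w_i,w'_l)\le\dist(g_{il},w_i)+\dist(g_{il},w'_l)$. Hence $\spr(M)^2\le8\beta^2$, and $\spr(\Sigma)^2\le16\beta^2$ by \eqref{abs}.

The $v_t$ form an orthonormal basis of $(\ker M)^\perp$, so $\|M-\hat M\|^2=\sum_t\res(Mv_t,w'_{l_t})^2$. Write $(Mv)_i=\sum_lv_lg_{il}$. The triangle inequality for $\sin$ gives
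\[
\res(Mv_t,w'_{l_t})^2\le2\sum_i\dist((Mv_t)_i,w_i)^2+\sum_i\|(Mv_t)_i\|^2\|x_i-x'_{l_t}\|^2 .
\]
Summed over $t$, the first term is at most $2\beta^2$, by Bessel's inequality. The second term equals $\sum_\alpha\|(D_\alpha-x'_{l_t,\alpha}I)Mv_t\|^2$, which is at most
\[
2\sum_\alpha\|M(D'_\alpha-x'_{l_t,\alpha}I)v_t\|^2+2\sum_\alpha\|(D_\alpha M-MD'_\alpha)v_t\|^2 .
\]
Since $\|Mz\|=\|\Sigma z\|$ for all $z$, Proposition~\ref{prop:loc} gives $\E\|M-\hat M\|^2\le C\log(2r)\beta^2$. By Markov's inequality, such a bound holds with probability at least $0.99$. Finally, the map in Step~5 is a contraction that sends $M_0$ to $\mF$. So $\|\mF-\hat\mX\|\le\|M_0-M\|+\|M-\hat M\|$.
\end{proof}

\section{Optimality of the exponent}\label{sc:hard}

We encode a Boolean formula by a space of matrices. If the formula is satisfiable, the space has a well conditioned basis of rank-$1$ matrices. Otherwise it stays away from all rank-$1$ matrices.

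\subsection{A space of matrices}

Let $\Psi$ be a 3-SAT formula with three distinct variables in each clause. First replace each clause $\ell_1\vee\ell_2\vee\ell_3$ by the two clauses $\ell_1\vee\ell_2\vee\zeta$ and $\ell_3\vee\bar\zeta$, with a new variable $\zeta$. Next, following Gottlob \cite{Got}, make nine copies of each variable. Replace each clause by all clauses obtained by substituting, for each literal, the disjunction of five of its nine copies. The new formula $\Psi'$ has $q$ clauses, each with $10$ or $15$ literals, and it has three properties.
\begin{itemize}
\item[(a)] No clause contains complementary literals. For any two clauses, each has a literal whose negation is not in the other. This is ensured by the first replacement.
\item[(b)] If $\Psi'$ is satisfiable, so is $\Psi$. To see this, take the majority value of the copies of each variable.
\item[(c)] If $\Psi$ is satisfiable, then any four literals without a complementary pair are all true under some satisfying assignment of $\Psi'$. Indeed, copy a satisfying assignment and change at most four variables. Each true literal keeps five true copies, and these meet every set of five copies.
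\end{itemize}

Let $V$ be the set of occurrences of literals in $\Psi'$, and let $N=|V|\ge10q$. We regard clauses as disjoint subsets of $V$. Two distinct occurrences \emph{conflict} if they lie in the same clause or are complementary. A \emph{solution} is a set $\sigma\subseteq V$ without conflicts that meets every clause. Solutions exist if and only if $\Psi$ is satisfiable. Let $x_\sigma$ be the indicator vector of $\sigma$.

Let $\mS$ be the space of complex symmetric matrices $W$, indexed by $V$, such that
\begin{equation}\label{marg}
W_{ab}=0\ \text{ if $a,b$ conflict},\qquad\sum_{b\in\Gamma}W_{ab}=W_{aa}\ \text{ for all $a$ and all clauses $\Gamma$}.
\end{equation}
It contains $x_\sigma x_\sigma^T$ for every solution $\sigma$.

\begin{lem}\label{lem:no}
If $\Psi$ is unsatisfiable, then the second singular value of every $W\in\mS$ is at least $\|W\|/(900N^2)$.
\end{lem}
\begin{proof}
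Scale so that $\max|W_{ab}|=1$. Then $\|W\|_2\le\|W\|\le N$, so it suffices to find a $2\times2$ minor of modulus at least $1/900$. Suppose there is none. If $|W_{ab}|=1$, then either $a=b$ or $|W_{aa}W_{bb}|\ge1-1/900$. In both cases $|W_{aa}|\ge1/2$. By \eqref{marg}, every clause contains some $b$ with $|W_{ab}|\ge1/30$. Choose one in each clause. Two of the chosen elements $b,b'$ conflict, and neither equals $a$. Then $|W_{aa}W_{bb'}-W_{ab'}W_{ba}|\ge1/900$, a contradiction.
\end{proof}

\begin{lem}\label{lem:yes}
Suppose $\Psi$ is satisfiable. If a linear functional $\phi$ on $\mS$ has $|\phi(x_\sigma x_\sigma^T)|\le1$ for all solutions $\sigma$, then $|\phi(W)|\le60N^3\|W\|$ for all $W\in\mS$.
\end{lem}
\begin{proof}
Order the clauses and write
\[
\phi(W)=\sum_ag(a)W_{aa}+\sum_{\Gamma<\Gamma'}\ \sum_{a\in\Gamma,\,b\in\Gamma'}f(a,b)W_{ab}.
\]
For each pair $\Gamma<\Gamma'$, use (a) to choose $a_0\in\Gamma$ and $b_0\in\Gamma'$ that have no conflict with the other clause. Replace $f(a,b)$ by $f(a,b)-f(a,b_0)-f(a_0,b)+f(a_0,b_0)$. By \eqref{marg}, this change can be absorbed into $g$.

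Suppose $a\in\Gamma$ and $b\in\Gamma'$ do not conflict. By (c), some satisfying assignment makes $a,a_0,b,b_0$ true. Fix a true literal in every other clause. This gives four solutions, and the alternating sum of $\phi$ over them is $f(a,b)$. So $|f(a,b)|\le4$. It follows that $|\sum_{a\in\sigma}g(a)|\le3q^2$ for every solution $\sigma$.

If $a,a'$ lie in the same clause, then by (c) there are two solutions that differ only by exchanging them. So $|g(a)-g(a')|\le6q^2$. Fix a solution $\sigma$, and let $\sigma(a)$ be its element in the clause of $a$. By \eqref{marg} and symmetry, $t=\sum_{a\in\Gamma}W_{aa}$ does not depend on $\Gamma$. Hence
\[
\sum_ag(a)W_{aa}=t\sum_{a\in\sigma}g(a)+\sum_a\big(g(a)-g(\sigma(a))\big)W_{aa}.
\]
Altogether $|\phi(W)|\le(45q^2+6q^2N+2N^2)\|W\|$.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{thm:hard}
Fix $\delta\in(0,1]$ and $K_0\ge0$. Consider a randomized algorithm that takes a rational cubic tensor $\mF$ and $r,\kappa_1,\kappa_2,\gamma$, and runs in time polynomial in $\chi$ and the input length. Suppose that for every admissible $\mX$ with $\theta>0$, it returns with probability at least $0.9$ a sum $\hat\mX$ of at most $r$ rank-$1$ tensors such that
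\[
\|\mF-\hat\mX\|\le(n_1n_2n_3/\theta)^{K_0}\,\chi^{1-\delta}\,\beps .
\]
Then 3-SAT can be solved in randomized polynomial time in the same model of computation. In the Turing model this means $\mathrm{NP}=\mathrm{RP}$.
\end{theorem}
\begin{proof}
Let $r=\dim\mS\le N^2$. If $r=0$, then $\Psi$ is unsatisfiable, so assume $r\ge1$. By Gram--Schmidt and scaling by powers of two, compute a rational orthogonal basis $W_1,\dots,W_r$ of $\mS$ with $1\le\|W_i\|\le2$. Let $\mF$ be the $r\times(N+r)\times N$ tensor whose slices are the $W_i$, padded with $r$ zero rows. Then $\|\mF(y)\|\ge\|y\|$ for all $y$, and $\|\mF\|\le2N$. Fix an integer $K$ with $\delta K>7K_0+25$, and put
\[
\kappa_1=120N^7,\qquad\kappa_2=N^{K+2},\qquad\gamma=N^{-K}.
\]

Suppose $\Psi$ is unsatisfiable, and let $\hat\mX$ have rank at most $r$. Some unit vector $y\in\cpx^r$ annihilates the first factors of all but at most one of its terms. Then $\hat\mX(y)$ has rank at most one. By Lemma~\ref{lem:no},
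\begin{equation}\label{far}
\|\mF-\hat\mX\|\ge\|\mF(y)-\hat\mX(y)\|\ge1/(900N^2)\ge N^{-5}.
\end{equation}

Suppose $\Psi$ is satisfiable. By Lemma~\ref{lem:yes}, a functional that vanishes on all $x_\sigma x_\sigma^T$ is zero, so these matrices span $\mS$. Among them choose a basis $x_1x_1^T,\dots,x_rx_r^T$ of maximum volume. By Cramer's rule, the dual functionals $\phi_s$ satisfy the hypothesis of Lemma~\ref{lem:yes}. Define $a_s\in\cpx^r$ by $(a_s)_i=\phi_s(W_i)$. Then
\[
\mF=\sum_{s=1}^ra_s\otimes(x_s,0)\otimes x_s,\qquad\|A\|\le120N^5 .
\]
Moreover $\|y\|\le\|\mF(y)\|\le q\sqrt r\,\|A^Ty\|\le N^2\|A^Ty\|$. So $A$ has condition number at most $\kappa_1$.

Put $b_s=(x_s,N^{-K}e_s)$ and $\mX=\sum_sa_s\otimes b_s\otimes x_s$. We have $\sigma_{\min}(B)\ge N^{-K}$ and $\|B\|_2\le N^2$, so $\mX$ is admissible. The $x_s$ are distinct $0/1$ vectors with $q$ ones each, so $\theta\ge q^{-1/2}$. Also $\eps=N^{-K}\sqrt q\,\|A\|\le120N^{6-K}$, so $\beps\le122N^{6-K}$. Since $n_1n_2n_3/\theta\le N^7$ and $N\ge10$, the assumed error bound is at most
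\[
N^{7K_0}\cdot120N^{9+(1-\delta)K}\cdot122N^{6-K}\le N^{7K_0+20-\delta K}<N^{-5}.
\]

As $\chi$ is polynomial in $N$, we can run the algorithm for polynomially many steps. We accept if it returns a sum of at most $r$ rank-$1$ tensors with error below $N^{-5}$. This accepts a satisfiable formula with probability at least $0.9$. By \eqref{far}, it never accepts an unsatisfiable one.
\end{proof}

\begin{remark}
In this proof $\mF$ has rank $r$ if $\Psi$ is satisfiable. Otherwise, by \eqref{far}, its border rank exceeds $r$. So computing the border rank of a rational cubic tensor is NP-hard as well.
\end{remark}

\end{document}
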